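\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\Xe}{\cX_{\mathrm{el}}}
\newcommand{\Xm}{\cX_{\mathrm{mag}}}
\newcommand{\Xa}{\cX_{\mathrm{all}}}
\newcommand{\Oa}{\cO(|\alpha|^{-\infty})}
\newcommand{\pd}{\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
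\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Genericity and bifurcation of Weyl points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lyman and Weinstein recently constructed a pair of Weyl points for a body-centered cubic Schr\"odinger operator perturbed by a small equivariant magnetic potential. We show that Weyl points require no particular lattice, no symmetry, no smallness and no magnetic field. For every lattice in $\RR^3$ we prove (i) that for every periodic magnetic potential, including zero, a generic electric potential produces infinitely many Weyl points and no other band degeneracies, and that the same holds with the roles of the two potentials exchanged; (ii) that Weyl points bifurcate from every band degeneracy under suitable arbitrarily small perturbations; and (iii) that potentials with a threefold degeneracy are dense. This settles a conjecture of Drouot: the potentials all of whose degeneracies are conical form a dense set, as predicted, but not an open one.
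\end{abstract}

\maketitle

\section{Introduction}

At a Weyl point of a three-dimensional periodic operator, exactly two dispersion surfaces meet, and they form a nondegenerate cone. The first construction of such points in a continuum model is due to Lyman and Weinstein \cite{LW}. They start from an electric potential with the full symmetry of the body-centered cubic (BCC) lattice, and add a small magnetic potential which is equivariant under a group of order six. Under a non-degeneracy assumption, a threefold degeneracy then splits into two Weyl points. In this article we show that Weyl points are the rule for Schr\"odinger operators on any lattice: a generic operator has infinitely many of them, and has no other degeneracies.

\subsection*{Conical degeneracies of matrices and of differential operators}
A repeated eigenvalue of a Hermitian matrix is a condition of codimension three \cite{vNW}. Accordingly, Drouot \cite{Drouot} proved that a generic three-parameter family of matrices has only conical degeneracies. His argument uses arbitrary matrix perturbations, which are not available for differential operators. He conjectured \cite[Conjecture 1]{Drouot} that
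\begin{equation}\label{eq:conj}
\{V\in C^\infty(\RR^3/\ZZ^3):\ \text{all band degeneracies of } -\Delta+V \text{ are conical}\}
\end{equation}
is open and dense. Related genericity questions go back to Colin de Verdi\`ere \cite{CdV91}. At the edges of spectral gaps, generic simplicity was proved by Klopp and Ralston \cite{KR} and generic non-degeneracy by Tao and Yang \cite{TY}.

A statement such as \eqref{eq:conj} does not say that any degeneracy exists. Existence results have relied on symmetry: see \cite{FW} for Dirac points of honeycomb potentials and \cite{GZZ,DL} for degeneracies of cubic potentials. Drouot and Lyman \cite{DL} suggested that a parity-breaking perturbation should turn the cubic degeneracies into Weyl points; \cite{LW} breaks time-reversal symmetry instead. We know of no earlier proof that an operator $-\Delta+V$ can have a twofold Weyl point.

\subsection{Summary of main results}
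Let $\Lambda\subset\RR^3$ be any lattice, with dual $\Lambda^*$, and let $\TT=\RR^3/\Lambda$. To a pair $p=(A,V)$ of smooth real periodic potentials we associate
\[
H_p=-(\nabla+iA)^2+V,
\]
with dispersion maps $\mu_1(k)\le\mu_2(k)\le\cdots$. We perturb $p$ within one of three Fr\'echet spaces,
\[
\Xe=\{0\}\times C^\infty(\TT;\RR),\qquad \Xm=C^\infty(\TT;\RR^3)\times\{0\},\qquad \Xa=\Xe\oplus\Xm .
\]

\begin{definition}
A \emph{degeneracy} is a pair $(k_0,\mu_0)$ with $\mu_0=\mu_n(k_0)=\mu_{n+1}(k_0)$ for some $n$. As in \cite{LW}, it is a \emph{Weyl point} if the multiplicity is exactly two and the two dispersion maps have the form
\[
\mu_0+u\cdot\kappa\pm|B\kappa|+\cO(|\kappa|^2),\qquad \kappa=k-k_0\to0,
\]
with $u\in\RR^3$ and $B$ a real invertible $3\times3$ matrix.
\end{definition}

\subsection*{(I) Generic operators have infinitely many Weyl points}
In the first result one of the two potentials is prescribed arbitrarily, and only the other is varied.

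\begin{theorem}\label{thm:1}
Let $p_*$ be any pair of potentials, and let $\cX=\Xe$ or $\cX=\Xm$. For all $p$ in a dense $G_\delta$ subset of $p_*+\cX$:
\begin{enumerate}
\item $H_p$ has infinitely many Weyl points, with energies tending to $+\infty$;
\item every degeneracy of $H_p$ is a Weyl point;
\item no two Weyl points have the same quasimomentum.
\end{enumerate}
More precisely, for each $N$ the following conditions define an open dense subset of $p_*+\cX$: there is a Weyl point of energy greater than $N$, and (2), (3) hold for the degeneracies $\mu_n=\mu_{n+1}$ with $n\le N$.
\end{theorem}

Taking $p_*=0$ and $\cX=\Xe$ covers $-\Delta+V$. Taking $\cX=\Xm$ covers every electric potential, in particular those of \cite{LW}. No smallness is involved: intersecting over rational $\tau$, we see that for generic $A$ the operator $-(\nabla+i\tau A)^2+V$ satisfies (1)--(3) for a dense $G_\delta$ set of $\tau\in(0,\infty)$.

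\subsection*{(II) Weyl points bifurcate from every degeneracy}
The second result removes all hypotheses on the degeneracy from which Weyl points emerge.

\begin{theorem}\label{thm:2}
Let $(k_0,\mu_0)$ be a degeneracy of $H_{p_0}$, of any multiplicity. There are $p_j\to p_0$ in $C^\infty$ and Weyl points $(k_j,\mu_j)$ of $H_{p_j}$ with $(k_j,\mu_j)\to(k_0,\mu_0)$. If $H_{p_0}=-\Delta+V$, then the $H_{p_j}$ can also be taken of the form $-\Delta+V_j$.
\end{theorem}

In particular, purely electric perturbations produce Weyl points from the threefold point used in \cite{LW} and from each degeneracy in \cite{GZZ,DL}.

\subsection*{(III) Non-conical degeneracies are dense}

\begin{theorem}\label{thm:3}
Let $p_*$ and $\cX$ be as in Theorem \ref{thm:1}. For every $N$, the set of $p\in p_*+\cX$ for which $H_p$ has a threefold degeneracy of energy greater than $N$ is dense.
\end{theorem}

Thus the set \eqref{eq:conj} is residual and has empty interior. Drouot's conjecture is true as regards density and false as regards openness, and it becomes true as stated when restricted to finitely many bands. His definition of ``conical'' also asks that the other eigenvalues at the same quasimomentum be simple; this is part (3) of Theorem \ref{thm:1}.

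\begin{remark}\rm
Genericity cannot be dropped from Theorem \ref{thm:1}(1). If $A$ and $V$ are both even, then $\psi\mapsto\overline{\psi(-\,\cdot)}$ makes the effective Hamiltonians of Section \ref{sec:2} real, and there are no Weyl points. Our results also do not replace the explicit information in \cite{LW}, which locates two Weyl points along a prescribed symmetric family. We do not know whether the set defined by (1) alone has interior points.
\end{remark}

\subsection{Proof strategy and organization of the paper}
Section \ref{sec:2} reduces the problem near a degeneracy to a matrix-valued function.

\subsubsection*{On the proof of Theorem \ref{thm:1}(2)}
We need a form of the strong Arnold hypothesis \cite{CdV88}. For two eigenfunctions, it fails exactly when they have the same modulus or, for magnetic perturbations, the same current. This is a phase retrieval problem; see \cite{JP} for the Helmholtz equation. In Section \ref{sec:3} we show that a potential admitting such a pair is locally determined by functions of two variables, and is therefore exceptional.

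\subsubsection*{On the proof of Theorem \ref{thm:2}}
Section \ref{sec:4} studies the second variation of a degeneracy under rapidly oscillating perturbations. If no Weyl points occur nearby, then degeneracies come in curves along which this variation is asymptotically constant. But the variation determines the energy and, in the setting of Theorem \ref{thm:2}, the quasimomentum up to sign. Section \ref{sec:5} combines this with a second-order open mapping argument in the style of \cite[Chapter 20]{AS}. Our use of unique continuation is close in spirit to that of Greilhuber and Kepplinger \cite{GK}, who proved the strong Arnold hypothesis for Laplace--Beltrami operators outside a set of infinite codimension.

\subsubsection*{On the proof of Theorem \ref{thm:1}(1) and Theorem \ref{thm:3}}
In Section \ref{sec:6} we take three nearly parallel plane waves of very high energy, and make them exactly degenerate by a perturbation which is small in $C^\infty$. They are separated from all other bands because they move faster. This belongs to the tradition of high-energy perturbation theory \cite{Karp,Par}, but the argument is self-contained. Section \ref{sec:4} then converts the threefold point into Weyl points.

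\subsection{Notation and conventions}
We write $D=-i\nabla$, and $q=(a,W)$ for a perturbation of $p$. Integrals are over $\TT$ with normalized measure. Inner products are conjugate-linear in the first argument. The traceless part of a matrix $M$ is $M^\circ$. A prime on $H$, $M$ or $U$ denotes differentiation in $p$.

\section{Effective Hamiltonians Near a Degeneracy}\label{sec:2}

\subsection{Floquet-Bloch theory}
The $\mu_n(k)$ are the eigenvalues of $H(k,p)=(D+k+A)^2+V$ on $L^2(\TT)$. They are continuous in $(k,p)$ and $\Lambda^*$-periodic in $k$. We identify an eigenfunction $\phi$ with the Bloch function $\psi=e^{ik\cdot x}\phi$, which solves $H_p\psi=\mu\psi$ on $\RR^3$. The operator $\Pi$ acts as $D+k+A$ on $\phi$ and as $D+A$ on $\psi$. Thus
\[
H=\Pi^2+V,\qquad H'[q]=a\cdot\Pi+\Pi\cdot a+W .
\]
We use Aronszajn's unique continuation theorem \cite{Aron}: a solution of $H_p\psi=\mu\psi$ on $\RR^3$ which vanishes to infinite order at a point is zero.

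\subsection{Reduction to a finite-dimensional problem}
Let $\mu_0$ be an eigenvalue of $H(k_0,p_0)$ of multiplicity $m$, and let $U_0$ be an isometry of $\CC^m$ onto its eigenspace. As an operator $H^2\to L^2$, $H(k,p)$ is polynomial in $(k,p)\in\RR^3\times C^1$. Hence the spectral projection $P$ for the eigenvalues near $\mu_0$ is smooth near $(k_0,p_0)$, and so are
\begin{equation}\label{eq:M}
U=PU_0(U_0^*PU_0)^{-1/2},\qquad M(k,p)=U^*H(k,p)U .
\end{equation}
The eigenvalues of $H(k,p)$ near $\mu_0$ are those of $M(k,p)$.

\begin{lemma}\label{lem:M}
Suppose $M(k,p)=\mu I$. Let $G$ be the inverse of $H-\mu$ on the orthogonal complement of the eigenspace, extended by zero. Then
\begin{align}
\pd_kM[\xi]&=2U^*(\xi\cdot\Pi)U,\qquad M'[q]=U^*H'[q]U,\label{eq:first}\\
M''[q,q]&=2U^*|a|^2U-2U^*H'[q]GH'[q]U+2\big[M'[q],U^*U'[q]\big].\label{eq:second}
\end{align}
Moreover, $(k,\mu)$ is a Weyl point if and only if $m=2$ and $\pd_kM^\circ$ is invertible.
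\end{lemma}

\begin{proof}
Differentiating $HU=UM$ gives $H'U+(H-\mu)U'=UM'$. This and its analogue in $k$ yield \eqref{eq:first}, and also $U'=UU^*U'-GH'U$. A second differentiation gives $M''=U^*H''U+2U^*H'U'-2U^*U'M'$, which is \eqref{eq:second}. For $m=2$ the eigenvalues are $\frac12\tr M\pm\|M^\circ\|$, and the operator norm is a Euclidean norm on traceless Hermitian $2\times2$ matrices. The last claim follows by Taylor expansion.
\end{proof}

By the implicit function theorem, Weyl points are isolated, persist under perturbation, and depend smoothly on $p$; compare \cite[Theorem 1.4]{LW}.

A \emph{marking} of a degeneracy is a nonzero traceless Hermitian operator $C$ on its eigenspace. Let $\psi_j$ be orthonormal eigenvectors of $C$, with eigenvalues $\epsilon_j$. We set
\begin{align}
\rho_C&=\sum_j\epsilon_j|\psi_j|^2,\qquad J_C=\sum_j\epsilon_j\Re(\overline{\psi_j}\,\Pi\psi_j),\notag\\
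\ell_C(q)&=\tr(CM'[q])=\int (W\rho_C+2a\cdot J_C),\notag\\
Q_C(q)&=\sum_j\epsilon_j\Big(\|a\psi_j\|^2-\big\langle H'[q]\psi_j,GH'[q]\psi_j\big\rangle\Big).\label{eq:Q}
\end{align}
The degeneracy is \emph{$\cX$-transversal} if no $\ell_C$ vanishes on $\cX$. Equivalently, $(M^\circ)'$ maps $\cX$ onto the traceless Hermitian matrices.

\section{Generic Degeneracies Are Conical}\label{sec:3}

In this section $\cX=\Xe$ or $\Xm$.

\subsection{Eigenfunctions with equal modulus or current}

\begin{proposition}\label{prop:pair}
For $p$ in a residual subset of $p_*+\cX$, no marking $C$ of rank two, at any degeneracy, has $\ell_C=0$ on $\cX$.
\end{proposition}

\begin{proof}
Such a marking gives orthonormal Bloch eigenfunctions $\psi_1,\psi_2$ with the same $(k,\mu)$. They have the same modulus if $\cX=\Xe$, and the same current $\Re(\overline{\psi_j}\Pi\psi_j)$ if $\cX=\Xm$. By unique continuation they are not proportional on any open set. Where a solution is nonzero, write it as $e^{b+i\theta}$. The equation becomes
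\begin{equation}\label{eq:polar}
V-\mu=\Delta b+|\nabla b|^2-|\nabla\theta+A|^2,\qquad \nabla\cdot\big(e^{2b}(\nabla\theta+A)\big)=0 .
\end{equation}

{\it Case 1 ($\cX=\Xe$).} If $\nabla\times A\equiv0$, a gauge transformation and a shift of $k$ reduce us to $A=0$. In that case we first discard the meager set of $V$ with a degeneracy at some $k\in\frac12\Lambda^*$. Its meagerness is classical \cite{Albert}: at these eight quasimomenta there are real eigenbases, and $W=\psi_1\psi_2$ makes $M'$ non-scalar and so lowers the multiplicity.

Locally write $\psi_1=e^{b+i(u+v)}$ and $\psi_2=e^{b+i(u-v)}$, and set $X=\nabla u+A$, $Y=\nabla v$. Then \eqref{eq:polar} gives
\begin{gather}
\nabla\cdot X+2\nabla b\cdot X=0,\qquad \nabla\cdot Y+2\nabla b\cdot Y=0,\qquad X\cdot Y=0,\label{eq:sys}\\
V=\mu+\Delta b+|\nabla b|^2-|X|^2-|Y|^2.\label{eq:V}
\end{gather}
The field $Y$ does not vanish on any open set. Neither does $X$, within the region where $\nabla\times A\ne0$. If $A=0$ and $X$ vanished on an open set, then $\psi_2$ would be a multiple of $\overline{\psi_1}$. This forces $2k\in\Lambda^*$, which we have excluded. Hence $X,Y\neq0$ at some rational point $x_0$. After one of countably many rotations of the coordinates, $X_3Y_3\ne0$ there.

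Differentiate the last equation of \eqref{eq:sys} in $x_3$. The three equations are then linear in $(\pd_3^2u,\pd_3^2v,\pd_3b)$, with matrix
\[
\begin{pmatrix}1&0&2X_3\\0&1&2Y_3\\Y_3&X_3&0\end{pmatrix}
\]
of determinant $-4X_3Y_3\neq0$. So they have the form \eqref{eq:CK}, with orders $2,2,1$. By Lemma \ref{lem:jets} and \eqref{eq:V}, a jet of $V$ at $x_0$ of sufficiently high order lies in a fixed meager set. The jet map is continuous and open, so $V$ lies in a meager set. Take the union over $x_0$ and the rotations.

{\it Case 2 ($\cX=\Xm$).} Write $\psi_j=e^{b_j+i\theta_j}$, let $J$ be the common current, and set $v=\theta_1-\theta_2$ and $g=e^{-2b_1}-e^{-2b_2}$. Then $\nabla v=gJ$. If $g$ vanished on an open set, the $\psi_j$ would be proportional there. So $g\ne0$ at a rational point $x_0$, and near it \eqref{eq:polar} gives
\[
\Delta b_j=V-\mu-|\nabla b_j|^2+e^{-4b_j}g^{-2}|\nabla v|^2,\qquad \Delta v=g^{-1}\nabla g\cdot\nabla v .
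\]
This has the form \eqref{eq:CK}, and $\nabla\times A=\nabla(e^{-2b_1}/g)\times\nabla v$. The map from $A$ to a jet of $(\nabla\times A)_3$ at $x_0$ is continuous, linear and onto. We conclude as in Case 1.
\end{proof}

\subsection{Transversality for finitely many bands}
Let $\mathcal G_N$ be the set of $p\in p_*+\cX$ for which every degeneracy $\mu_n=\mu_{n+1}$ with $n\le N$ is a Weyl point.

\begin{proposition}\label{prop:GN}
The set $\mathcal G_N$ is open and dense.
\end{proposition}

\begin{proof}
Openness follows from Lemma \ref{lem:M} and the compactness of $\RR^3/\Lambda^*$. For density, let $p_0$ be as in Proposition \ref{prop:pair}, and let $(q_i)$ be a dense sequence in $\cX$.

We claim that there is $d$ with the following property. For all $p$ near $p_0$, all $k$ and all $n\le N$, no rank-two marking of $\mu_n(k)$ has $\ell_C=0$ on $\mathcal W=\operatorname{span}(q_1,\dots,q_d)$. Otherwise we obtain $p_d\to p_0$ and orthonormal pairs of eigenfunctions, with bounded quasimomenta and energies, whose functionals vanish on $q_1,\dots,q_d$. These eigenfunctions are bounded in $H^2$, so a subsequence converges in $H^1$. The limit contradicts the choice of $p_0$.

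Let $\mathcal B$ be a small ball in $\mathcal W$. For $n\le N$ and $m\ge2$, let $\Sigma_{n,m}$ be the set of $(k,q)\in\RR^3\times\mathcal B$ at which $\mu_n$, for the potentials $p_0+q$, has multiplicity exactly $m$. Near each of its points it is the zero set of $M^\circ$.

For $m=2$, the claim says that $\Sigma_{n,2}$ is a manifold of codimension three. By Sard's theorem, almost every $q$ is a regular value of its projection to $\mathcal B$. For such $q$, $\pd_kM^\circ$ is invertible at all corresponding points.

For $m\ge3$, fix a three-dimensional subspace of the eigenspace. The traceless Hermitian $C$ on it with $\ell_C=0$ on $\mathcal W$ form a linear space on which $\det$ vanishes only at $0$. Since $\det(-C)=-\det C$, this space has dimension at most one. So $(M^\circ)'$ has rank at least seven. Thus $\Sigma_{n,m}$ is covered by countably many manifolds of codimension seven, and its projection to $\mathcal B$ has measure zero. Hence $p_0+q\in\mathcal G_N$ for almost every $q\in\mathcal B$.
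\end{proof}

\section{Rapidly Oscillating Perturbations}\label{sec:4}

Fix $0\ne\alpha_0\in\Lambda^*$ and let $\omega=\alpha_0/|\alpha_0|$; such directions are dense in the sphere. Fix also $b\in\RR^3$ with $b\perp\omega$, $c\in\RR$ and $f\in C^\infty(\TT;\RR)$. An \emph{oscillating family} is
\[
q_\alpha=2\cos(\alpha\cdot x)f(x)\,(b,c),
\]
where $\alpha$ tends to infinity through positive integer multiples of $\alpha_0$. It lies in $\Xe$ if $b=0$, and in $\Xm$ if $c=0$.

At a degeneracy, $M'[q_\alpha]=\Oa$ by integration by parts, while $\|q_\alpha\|_{C^1}=\cO(|\alpha|)$. So if $y_\alpha$ is $\Oa$ in $\RR^3\times C^1$, then \eqref{eq:second} gives, for the full Hessian in $(k,p)$,
\begin{equation}\label{eq:hess}
\tr\big(C\,d^2M[q_\alpha+y_\alpha,q_\alpha+y_\alpha]\big)=2Q_C(q_\alpha)+\Oa .
\end{equation}
Two marked degeneracies $(k,\mu,C)$ and $(\tilde k,\tilde\mu,\tilde C)$ of the same operator are \emph{$\cX$-tangent} if $Q_C(q_\alpha)-Q_{\tilde C}(q_\alpha)=\Oa$ for every oscillating family in $\cX$.

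\subsection{Expansion of the second variation}
Consider any finite family of Bloch eigenfunctions $\psi_j$ of $H=H_p$, with energies $\mu_j$ and real weights $\epsilon_j$. Define $Q$ by \eqref{eq:Q}, each term with its own reduced resolvent. For a periodic differential operator $\cD$, let
\[
\Theta(\cD)=\sum_j\epsilon_j\overline{\psi_j}\,\cD\psi_j\in C^\infty(\TT).
\]
We apply this to the family of one marking $C$, writing $\Theta_C$, and to the difference of two markings.

\begin{lemma}\label{lem:exp}
Let $Z=f\,b\cdot\Pi+b\cdot\Pi\,f+cf$. There is an asymptotic expansion
\begin{equation}\label{eq:exp}
Q(q_\alpha)\sim2|b|^2\int f^2\Theta(1)-2\sum_{n\ge0}|\alpha|^{-2n-2}\int\Theta(ZZ_n).
\end{equation}
Here $Z_0=Z$ and $Z_1=(2\omega\cdot\Pi)^2Z-[H,Z]$. In general $Z_n$ is $(2\omega\cdot\Pi)^{2n}Z$ plus terms obtained from $Z$ by fewer than $2n$ operations of the form $\cD\mapsto2(\omega\cdot\Pi)\cD$ or $\cD\mapsto[H,\cD]$.
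\end{lemma}

\begin{proof}
Since $b\perp\alpha$, we have $H'[q_\alpha]\psi_j=(e^{i\alpha\cdot x}+e^{-i\alpha\cdot x})Z\psi_j$. Put $Y_\alpha=2\alpha\cdot\Pi+H-\mu_j$, so that $(H-\mu_j)e^{i\alpha\cdot x}=e^{i\alpha\cdot x}(|\alpha|^2+Y_\alpha)$. For smooth $u$, the projection of $e^{i\alpha\cdot x}u$ onto the eigenspace is $\Oa$. Therefore, in $L^2$,
\[
G(e^{i\alpha\cdot x}u)=e^{i\alpha\cdot x}\sum_{l=0}^{N}(-1)^l|\alpha|^{-2l-2}Y_\alpha^lu+\cO(|\alpha|^{-N-1}).
\]
Insert this in \eqref{eq:Q}. Terms containing $e^{\pm2i\alpha\cdot x}$ are $\Oa$, and terms odd in $\alpha$ cancel. Finally, $Y_\alpha\cD\psi_j=\big(2(\alpha\cdot\Pi)\cD+[H,\cD]\big)\psi_j$. A word of length $l$ with $i$ factors $\alpha\cdot\Pi$ contributes to the power $|\alpha|^{i-2l-2}$. This power equals $-2n-2$ only if $l\le2n$, with equality only if $i=l$.
\end{proof}

\subsection{Recovering the energy and the quasimomentum}

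\begin{lemma}\label{lem:energy}
Let $\cX=\Xe$ or $\Xm$. If $(k,\mu,C)$ and $(\tilde k,\tilde\mu,\tilde C)$ are $\cX$-tangent and $\rho_C\not\equiv0$, then $\mu=\tilde\mu$.
\end{lemma}

\begin{proof}
For $\Theta=\Theta_C-\Theta_{\tilde C}$, all coefficients in \eqref{eq:exp} vanish. The leading one gives $\Theta(1)=0$, that is, $\rho_C=\rho_{\tilde C}$. For the next one we use
\begin{align*}
\langle f\psi_j,(H-\mu_j)f\psi_j\rangle&=\int|\nabla f|^2|\psi_j|^2,\\
(f\,b\cdot\Pi+b\cdot\Pi f)^2&=4f(b\cdot\Pi)^2f+2f\,(b\cdot\nabla)^2f-(b\cdot\nabla f)^2,
\end{align*}
where the last two terms are multiplication operators. For either choice of $\cX$, we get $\int\Theta(f(\xi\cdot\Pi)^2f)=0$ for a dense set of unit vectors $\xi$, hence for all. Sum over an orthonormal basis and use the first identity again:
\[
0=\sum_j\epsilon_j\int\big(|\nabla f|^2+(\mu_j-V)f^2\big)|\psi_j|^2=(\mu-\tilde\mu)\int f^2\rho_C .
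\]
Since $f$ is arbitrary, $\mu=\tilde\mu$.
\end{proof}

Theorem \ref{thm:2} concerns two settings:
\[
\text{(M)}\quad \cX=\Xa;\qquad\qquad\text{(N)}\quad A=0\text{ and }\cX=\Xe .
\]

\begin{lemma}\label{lem:moments}
Assume (M) or (N), and let $(k,\mu,C)$ be a marked degeneracy.
\begin{enumerate}
\item Suppose it is $\cX$-tangent to $(\tilde k,\tilde\mu,\tilde C)$, and in case (N) that $2k\notin\Lambda^*$. Then $\tilde k\equiv\pm k\pmod{\Lambda^*}$.
\item Suppose $\ell_C=0$ on $\cX$, and in case (N) that either $2k\notin\Lambda^*$ or the $\psi_j$ are real. Then $Q_C$ is positive definite on subspaces of $\cX$ of arbitrarily large dimension.
\end{enumerate}
\end{lemma}

\begin{proof}
For a weighted family put $F(x,y)=\sum_j\epsilon_j\overline{\psi_j(x)}\psi_j(y)$, so that $\Theta(\cD)(x)=\cD_yF(x,y)|_{y=x}$. If all $\mu_j$ are equal, then $\Theta=0$ implies $F=0$, by unique continuation in $y$.

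In case (N), $\overline{\psi_j}$ is a Bloch eigenfunction contributing to $Q$ exactly as $\psi_j$ does. We therefore replace each $\psi_j$ by the pair $\psi_j,\overline{\psi_j}$, with weights $\epsilon_j/2$. This replaces $F$ by the symmetric kernel $\Re F$. Under our hypotheses the kernel $F_C$ of the marking $C$ remains nonzero, because functions with distinct quasimomenta are linearly independent. So $\Theta_C\ne0$ in both cases.

Suppose that a family has $\Theta\ne0$, and let $r$ be the least order of an operator not annihilated by $\Theta$. On operators of order $r$, $\Theta$ depends only on the principal symbol. Hence
\[
\sigma(x,\xi)=\Theta\big((\xi\cdot\Pi)^r\big)(x)
\]
is a homogeneous polynomial of degree $r$ in $\xi$, not identically zero. It is real, since $\int f^2\sigma=\int\Theta(f(\xi\cdot\Pi)^rf)$. In case (N), $r$ is even, since the leading Taylor term of a symmetric kernel at the diagonal is even in $y-x$.

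If $r=2n$, take $b=0$ and $c=1$. Then \eqref{eq:exp} gives
\begin{equation}\label{eq:even}
Q(q_\alpha)=-2^{r+1}|\alpha|^{-r-2}\Big(\int f^2\sigma(x,\omega)+o(1)\Big).
\end{equation}
If $r=2n+1$, the terms of \eqref{eq:exp} before the $n$-th vanish. The coefficients of $c^2$ and $c$ in $ZZ_n$ have orders $2n$ and $2n+1$, so
\begin{equation}\label{eq:odd}
Q(q_\alpha)=-2|\alpha|^{-r-1}\Big(\frac{2^{r+1}c}{r}\int f^2\,b\cdot\nabla_\xi\sigma(x,\omega)+R(f)+o(1)\Big),
\end{equation}
where the quadratic form $R$ does not depend on $c$. A nonzero odd polynomial is not constant on the sphere. So $b\cdot\nabla_\xi\sigma(x,\omega)\ne0$ for some $x$ and some admissible $\omega$ and $b\perp\omega$. In both parities we conclude that $Q(q_\alpha)\neq\Oa$ for some oscillating family in $\cX$.

(1) By the above, $\Theta_C=\Theta_{\tilde C}$. Evaluating on $\cD H$ gives $\mu\Theta_C(\cD)=\tilde\mu\Theta_C(\cD)$ for all $\cD$, so $\mu=\tilde\mu$. Hence $F_C=F_{\tilde C}\ne0$, and comparing quasimomenta in $y$ proves the claim.

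(2) Take $\Theta=\Theta_C$. Since $\rho_C=0$, we have $r\ge1$. If $r$ is even, the identity $\Theta((\xi\cdot\Pi)^{r-2}(H-\mu))=0$ shows that $\sigma$ is harmonic in $\xi$. It therefore has mean zero on the sphere, and $\sigma(\cdot,\omega)<0$ on some open set for some admissible $\omega$. Let $f$ range over any finite-dimensional space of functions supported in that set. By \eqref{eq:even}, $Q(q_\alpha)$ is positive definite in $f$ for large $\alpha$. If $r$ is odd, take $f$ supported where $b\cdot\nabla_\xi\sigma$ has a fixed sign. Then choose $c$ large with the opposite sign, and use \eqref{eq:odd}.
\end{proof}

\subsection{Degeneracies with no Weyl points nearby}

\begin{lemma}\label{lem:curve}
Let $\cX$ be any of the three spaces, and let $(k_0,\mu_0)$ be an $\cX$-transversal twofold degeneracy of $H_{p_0}$. Suppose that a neighborhood $\cU$ of $(k_0,\mu_0,p_0)$ in $\RR^3\times\RR\times(p_0+\cX)$ contains no Weyl point. Then $\cU$ contains a smooth curve $(k(t),\mu(t),p_1)$ of twofold degeneracies, with $p_1$ fixed and $\dot k\ne0$, carrying markings $C(t)$ which are pairwise $\cX$-tangent.
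\end{lemma}

\begin{proof}
Shrink $\cU$ so that $M$ is defined and all zeros of $M^\circ$ in it are transversal. Choose a zero $(k_1,p_1)$ at which the rank $r$ of $\pd_kM^\circ$ is largest; by hypothesis $r\le2$. Let $\kappa$ range over an $r$-dimensional subspace on which $\pd_kM^\circ$ is injective, and let $\xi$ lie outside this subspace. Choose $q_1,\dots,q_{3-r}\in\cX$ whose images under $(M^\circ)'$ span a complement of the range of $\pd_\kappa M^\circ$.

Given $q\in\cX$, solve
\begin{equation}\label{eq:implicit}
M^\circ\Big(k_1+\kappa+t\xi,\ p_1+sq+\sum_iy_iq_i\Big)=0
\end{equation}
for $(\kappa,y)$ as functions of $(t,s)$. This is possible for $t$ in a compact interval independent of $q$, and $s$ small depending on $q$. By maximality of $r$, $\pd_kM^\circ[\xi]$ stays in the range of $\pd_\kappa M^\circ$. Differentiating \eqref{eq:implicit} in $t$ therefore gives $\pd_ty=0$. At $s=0$ we get $y=0$, and $k(t)=k_1+\kappa(t,0)+t\xi$ is the required curve.

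Define the traceless matrix $C(t)$ by $\tr(C\pd_\kappa M)=0$ and $\ell_C(q_i)=\delta_{i1}$. Take $q=q_\alpha$ and differentiate \eqref{eq:implicit} at $s=0$. One derivative gives $\pd_s(\kappa,y)=\Oa$. Two derivatives and \eqref{eq:hess} give
\[
\pd_s^2y_1=-2Q_{C(t)}(q_\alpha)+\Oa .
\]
The left side does not depend on $t$.
\end{proof}

\begin{proposition}\label{prop:distinct}
Let $\cX=\Xe$ or $\Xm$. On an open dense subset of $\mathcal G_N$, the Weyl points $\mu_n=\mu_{n+1}$ with $n\le N$ have distinct quasimomenta.
\end{proposition}

\begin{proof}
Locally in $\mathcal G_N$, these Weyl points form finitely many smooth branches. It suffices to show that two distinct branches $(k(p),\mu(p))$ and $(\tilde k(p),\tilde\mu(p))$ cannot have $k=\tilde k$ on an open set.

At a Weyl point, $C\mapsto\xi_C=\tr(C\pd_kM)\in\RR^3$ is an isomorphism. Differentiating $M^\circ=0$ twice along $p+sq_\alpha$ gives $\xi_C\cdot\pd_s^2k=-2Q_C(q_\alpha)+\Oa$. Some $C$ has $\rho_C\not\equiv0$, since otherwise $\overline{\psi_1}\psi_2\equiv0$, contrary to unique continuation. Choose $\tilde C$ with $\xi_{\tilde C}=\xi_C$. If $k=\tilde k$ near $p$, the two markings are $\cX$-tangent. Lemma \ref{lem:energy} gives $\mu=\tilde\mu$, so the branches coincide.
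\end{proof}

\section{Weyl Points Arising from an Arbitrary Degeneracy}\label{sec:5}

\begin{proof}[Proof of Theorem \ref{thm:2}]
We work in setting (M) for the first assertion and (N) for the second. Call $k$ \emph{exceptional} if we are in setting (N) and $2k\in\Lambda^*$. Let $m$ be the multiplicity of $\mu_0$.

{\it Step 1 (Making the differential surjective).} Let $\mathcal S$ be the space of traceless Hermitian $m\times m$ matrices if $k_0$ is not exceptional. If $k_0$ is exceptional, let $U_0$ consist of real Bloch functions and let $\mathcal S$ be the traceless real symmetric matrices. In both cases $F(p)=M^\circ(k_0,p)$ takes values in $\mathcal S$.

Let $F',F''$ denote the derivatives at $p_0$ along $\cX$, and consider the quadratic map
\[
\ker F'\ni q\mapsto F''[q,q]\in\mathcal S/\ran F' .
\]
If $0\ne C\in\mathcal S$ is orthogonal to $\ran F'$, then $\ell_C=0$ on $\cX$. By \eqref{eq:second}, $\tr(CF''[q,q])=2Q_C(q)$ on $\ker F'$. By Lemma \ref{lem:moments}(2), this form takes positive values on every subspace of finite codimension. Lemma \ref{lem:quad} now provides a zero $q_0$ of the quadratic map at which its differential is onto.

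Choose finite-dimensional spaces $Y_0\subset\ker F'$ and $Y_1\subset\cX$ such that this differential maps $Y_0$ isomorphically onto $\mathcal S/\ran F'$, and $F'$ maps $Y_1$ isomorphically onto $\ran F'$. The map
\[
(y_0,y_1)\mapsto\varepsilon^{-2}F\big(p_0+\varepsilon(q_0+y_0)+\varepsilon^2y_1\big)
\]
extends smoothly to $\varepsilon=0$, where it equals $F'y_1+\frac12F''[q_0+y_0,q_0+y_0]$. The latter has a nondegenerate zero with $y_0=0$. By the implicit function theorem, there are $p_\varepsilon\to p_0$ at which $F$ vanishes and is a submersion onto $\mathcal S$.

Near $p_\varepsilon$, $F$ takes every small value in $\mathcal S$, including values with an eigenvalue of multiplicity exactly two. By \eqref{eq:first}, the differential of the corresponding $2\times2$ matrix is a compression of $U^*H'U$, so its traceless part is still onto. Thus, if $k_0$ is not exceptional, there are transversal twofold degeneracies arbitrarily close to $(k_0,\mu_0,p_0)$.

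{\it Step 2 (Leaving an exceptional quasimomentum).} If $k_0$ is exceptional, Step 1 lets us assume that $m=2$ and that $\Re M^\circ$ is a submersion in $V$ onto the traceless real symmetric matrices. Complex conjugation of Bloch functions and \eqref{eq:M} give $M(k_0-\kappa,p)=\overline{M(k_0+\kappa,p)}$. Solve $\Re M^\circ=0$ for two parameters in $V$. By uniqueness they are even functions of $\kappa$. The remaining quantity $\Im M_{12}$ is then continuous and odd in $\kappa$, so it vanishes somewhere on every small sphere. This gives degeneracies at non-exceptional quasimomenta arbitrarily nearby, and we apply Step 1 to them.

{\it Step 3 (Weyl points).} Suppose that some neighborhood of $(k_0,\mu_0,p_0)$ contains no Weyl point. By Steps 1 and 2, it contains a transversal twofold degeneracy at a non-exceptional quasimomentum. Lemma \ref{lem:curve} gives a curve of pairwise tangent degeneracies with non-exceptional $k(t)$ and $\dot k\ne0$. By Lemma \ref{lem:moments}(1), $k(t)$ lies in the discrete set $\pm k(0)+\Lambda^*$. This is a contradiction.
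\end{proof}

\section{Threefold Degeneracies and Weyl Points at High Energy}\label{sec:6}

\begin{proposition}\label{prop:high}
Let $p=(A,V)$ be arbitrary, let $\cX=\Xe$ or $\Xm$, and let $N>0$. Every neighborhood of $p$ in $p+\cX$ contains potentials with a threefold degeneracy of energy greater than $N$. It also contains potentials with a Weyl point of energy greater than $N$.
\end{proposition}

The proof occupies Sections \ref{sec:6.1}--\ref{sec:6.5}. It uses a large integer $n$, a large exponent $K$, and a small parameter
\[
h\in[h_0,2h_0],\qquad h_0=n^{-K}.
\]
We write $X\lesssim Y$ if $X\le n^{C}Y$ for all large $n$, with $C$ independent of $K$. Only finitely many such $C$ occur. We fix $K$ much larger than all of them, and then let $n\to\infty$. In this section $C$ and $c$ denote positive constants.

\subsection{Three nearly parallel plane waves}\label{sec:6.1}

\begin{lemma}
$\Lambda^*$ has a basis with $0<k_1\cdot k_2<\min(|k_1|^2,|k_2|^2)$.
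\end{lemma}

\begin{proof}
Let $a$ be a shortest nonzero vector of $\Lambda^*$. Suppose $\beta\cdot a/|a|^2\notin\ZZ$ for some $\beta\in\Lambda^*$. Then $\Lambda^*\cap\operatorname{span}(a,\beta)$ has a basis $a,b$ with $0<a\cdot b\le|a|^2/2$, and we extend it to a basis of $\Lambda^*$. Otherwise $\Lambda^*=\ZZ a\oplus(\Lambda^*\cap a^\perp)$, and we repeat the argument in $a^\perp$. If this fails too, there is an orthogonal basis $a,b,c$, and we take $b-a$, $c-a$, $a$.
\end{proof}

Let $v_j\in\Lambda$ satisfy $v_i\cdot k_j=2\pi\delta_{ij}$, and let $e$ be the unit vector along $v_1+nv_2+n^2v_3$. The plane lattice $\Gamma=\Lambda^*\cap e^\perp$ has the basis
\[
\gamma_1=nk_1-k_2,\qquad\gamma_2=nk_2-k_3,
\]
and we set $\gamma_3=0$. For large $n$,
\begin{equation}\label{eq:arith}
|\beta|\ge cn\quad(\beta\in\Gamma\setminus\{0\}),\qquad|e\cdot\beta|\ge cn^{-2}\quad(\beta\in\Lambda^*\setminus\Gamma).
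\end{equation}
Let $P_0$ be the projection onto the Fourier modes in $\Gamma$, and let $P_1=1-P_0$. Let $\iota:\CC^3\to L^2(\TT)$ send the standard basis to the functions $e^{i\gamma_j\cdot x}$. In this section $P=\iota\iota^*$ and $P^\perp=1-P$.

Define $\kappa_0\in e^\perp$ by $2\kappa_0\cdot\gamma_j=-|\gamma_j|^2$, so that $|\kappa_0|=\cO(n)$. Put $L=|D+\kappa_0|^2-|\kappa_0|^2$. On the mode $m_1\gamma_1+m_2\gamma_2$, $L$ equals
\[
d_1m_1(m_1-1)+d_2m_2(m_2-1)+d_3(m_1+m_2)(m_1+m_2-1),
\]
where $d_3=\gamma_1\cdot\gamma_2$ and $d_j=|\gamma_j|^2-d_3$ for $j=1,2$. All three coefficients are at least $cn^2$. Hence
\begin{equation}\label{eq:gap}
L\iota=0,\qquad L\ge cn^2\ \text{ on }\ran(P_0-P).
\end{equation}

Shifting $k$, assume $\int A=0$. Let $\chi\in\ran P_1$ solve $e\cdot\nabla\chi=-P_1(e\cdot A)$, and pass to the gauge $\tilde A=A+\nabla\chi$. By \eqref{eq:arith}, $\|\tilde A\|_{C^s}\le C_sn^2$ for every $s$. For the same reason, the functions
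\begin{equation}\label{eq:negl}
e\cdot\tilde A=P_0(e\cdot A),\qquad P_0\tilde A,\qquad P_0(|\tilde A|^2+V)-\int(|\tilde A|^2+V)
\end{equation}
are $\cO(n^{-\infty})$ in every $C^s$.

We use nine real parameters $z=(\lambda,\kappa,w)$, with $|z|\le1$. Here $\lambda\in\RR$, $\kappa\in e^\perp$, and $w$ is a Hermitian $3\times3$ matrix with zero diagonal. Let $W_w=\sum_{i\ne j}w_{ij}e^{i(\gamma_i-\gamma_j)\cdot x}$, and set
\[
q_w=(0,W_w),\ \ \theta=0\quad\text{if }\cX=\Xe;\qquad q_w=(hW_we,0),\ \ \theta=1\quad\text{if }\cX=\Xm .
\]
Take
\[
k=\frac{e}{2h}+\kappa_0+\kappa,\qquad\mu=\frac1{4h^2}+|\kappa_0|^2+\int(|\tilde A|^2+V)+\lambda .
\]
With $D_e=e\cdot D$ and $A_1=P_1\tilde A$, expanding the square gives
\begin{align}
\cH(z)&:=h\big(H(k,(\tilde A,V)+q_w)-\mu\big)=D_e+hT(h,z)+E,\label{eq:cH}\\
T(h,z)&=L+R+2\kappa\cdot(D+\kappa_0+A_1)+|\kappa|^2+W_w-\lambda+\theta(2hW_wD_e+h^2W_w^2),\notag\\
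R&=A_1\cdot(D+\kappa_0)+(D+\kappa_0)\cdot A_1+P_1(|\tilde A|^2+V).\notag
\end{align}
The operator $E$ collects the terms containing \eqref{eq:negl}. It has first order, and its coefficients and their $z$-derivatives are $\cO(n^{-\infty})$. Note that $P_0RP_0=0$. The six differences $\gamma_i-\gamma_j$ are distinct, so
\[
\cL z:=\iota^*\big(\pd_zT(0,0)z\big)\iota=\diag\big(2\kappa\cdot(\kappa_0+\gamma_j)-\lambda\big)+w .
\]
This is an isomorphism onto the Hermitian $3\times3$ matrices, with $\|\cL^{-1}\|\lesssim1$.

\subsection{An approximate threefold degeneracy}

\begin{lemma}\label{lem:formal}
There are polynomials $z(h)$ and $\Phi(h):\CC^3\to C^\infty(\TT)$ with $z(0)=0$, $\Phi(0)=\iota$ and $\iota^*\Phi(h)=I$, such that
\[
\cH_h:=D_e+hT(h,z(h))\qquad\text{satisfies}\qquad\|\cH_h\Phi(h)\|\lesssim h^{12}.
\]
Their coefficients are $\lesssim1$ in each fixed Sobolev norm.
\end{lemma}

\begin{proof}
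Start from $z=0$ and $\Phi=\iota$. Suppose that the polynomial $\cH_h\Phi(h)$ equals $h^jR_j$ plus higher powers of $h$, with $j\ge1$. Since $\Phi^*\cH_h\Phi$ is Hermitian, so is $\iota^*R_j$. Add $h^{j-1}z_1$ to $z$ and $h^{j-1}\Phi_1+h^j\Phi_2$ to $\Phi$, where $\Phi_1$ has range in $\ran(P_0-P)$ and $\Phi_2$ in $\ran P_1$. For $j\ge2$, this replaces $R_j$ by
\[
R_j+(\pd_zT(0,0)z_1)\iota+(L+R)\Phi_1+D_e\Phi_2 .
\]
Choose $z_1$ to cancel the $P$-component, using $\cL^{-1}$. Then choose $\Phi_1$ to cancel the $(P_0-P)$-component, using \eqref{eq:gap} and $P_0RP_0=0$. Finally choose $\Phi_2$ to cancel the $P_1$-component, using \eqref{eq:arith}. For $j=1$ we have $R_1=R\iota$ and $P_0R_1=0$, so only $\Phi_2$ is needed. Each step costs a fixed power of $n$, and we stop after eleven steps.
\end{proof}

\subsection{Separation from the other bands}

\begin{lemma}\label{lem:isol}
For some $h\in[h_0,2h_0]$, the operator $\cH_h^\perp=P^\perp\cH_hP^\perp$ on $\ran P^\perp$ has an inverse of norm at most $Ch^{-7}$ from $L^2$ to $H^2$.
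\end{lemma}

\begin{proof}
The family $\cH_h^\perp$ is self-adjoint, holomorphic of type (A), and has compact resolvent. So its eigenvalues $\nu(h)$ and normalized eigenvectors $\psi(h)$ can be chosen analytic on $[h_0,2h_0]$ \cite[Theorem VII.3.9]{Kato}. We claim that
\begin{equation}\label{eq:speed}
|\nu(h)|\le h_0\quad\Longrightarrow\quad\dot\nu(h)\ge1 .
\end{equation}
We have $\dot\nu=\langle\psi,(L+R+h\tilde R)\psi\rangle$, where $\tilde R$ has first order and coefficients $\lesssim1$. Suppose $|\nu|\le h_0$ and $\dot\nu<1$. Then $\|\psi\|_{H^1}\lesssim1$. Write $\psi_i=P_i\psi$. The eigenvalue equation gives $D_e\psi_1=\nu\psi_1-hP_1T\psi$. By \eqref{eq:arith}, $\|\psi_1\|_{H^{-1}}\lesssim h$, and by interpolation $\|\psi_1\|\lesssim h^{1/2}$. Since $P_0RP_0=0$, it follows that $|\langle\psi,R\psi\rangle|\lesssim h^{1/2}$. By \eqref{eq:gap},
\[
\dot\nu\ge cn^2\|\psi_0\|^2-|\kappa_0|^2\|\psi_1\|^2-o(1)=cn^2-o(1),
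\]
a contradiction. This proves \eqref{eq:speed}.

By \eqref{eq:speed}, each branch lies in $[-h_0^5,h_0^5]$ for a set of $h$ of measure at most $2h_0^5$. Moreover, only branches with $\nu(h_0)\le h_0$ can enter this interval. Since $\cH_{h_0}\ge\frac12h_0|D|^2-C/h_0$, there are $\cO(h_0^{-3})$ such branches. The excluded values of $h$ thus have measure $\cO(h_0^2)<h_0$. For any other $h$, we have $\|\psi\|\le h_0^{-5}\|\cH_h^\perp\psi\|$ on the domain of $\cH_h^\perp$.

Finally, $\cH_h-h|D|^2$ has first order and uniformly bounded coefficients. By interpolation, $\|\psi\|_{H^2}\le C(h^{-1}\|\cH_h^\perp\psi\|+h^{-2}\|\psi\|)$.
\end{proof}

\subsection{An exact threefold degeneracy}
Fix $h$ as in Lemma \ref{lem:isol}, and let $|z-z(h)|\le h^{10}$. Then $\cH(z)-\cH_h$ has norm $\lesssim h^{11}$ from $H^2$ to $L^2$. So $P^\perp\cH(z)P^\perp$ has an inverse $\mathcal R_z$ of norm $\cO(h^{-7})$ from $L^2$ to $H^2$. Define
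\[
\Phi_z=\iota-\mathcal R_zP^\perp\cH(z)\iota,\qquad S(z)=\Phi_z^*\cH(z)\Phi_z .
\]
The Schur complement $S(z)$ is Hermitian and satisfies
\[
\cH(z)\Phi_z=\iota S(z),\qquad\ker\cH(z)=\Phi_z\ker S(z).
\]
We have $\Phi_z-\Phi(h)=-\mathcal R_zP^\perp\cH(z)\Phi(h)$, which is $\lesssim h^4$ in $H^2$. Hence $\|\Phi_z-\iota\|_{H^2}\lesssim h$. Because $\iota^*\Phi_z=\iota^*\Phi(h)=I$, we also have
\[
\pd_zS=\Phi_z^*(\pd_z\cH)\Phi_z,\qquad S(z)=\Phi_z^*\cH(z)\Phi(h).
\]
Therefore $\|h^{-1}\pd_zS-\cL\|\lesssim h$ on the ball, and $\|S(z(h))\|\lesssim h^{12}$. It follows that $z\mapsto z-h^{-1}\cL^{-1}S(z)$ is a contraction of the ball into itself.

At its fixed point $S=0$, so $\mu$ is an eigenvalue of multiplicity exactly three. Its energy is $\mu=(1+o(1))/(4h^2)$. Since $|z|\lesssim h$, the perturbation satisfies $\|q_w\|_{C^s}\le n^{s+C-K}$. Given $s$, we take $K>s+C$, and this tends to zero. Undoing the change of gauge does not alter $q_w$. This proves the first assertion of Proposition \ref{prop:high}.

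\subsection{From the threefold degeneracy to Weyl points}\label{sec:6.5}
At the point just constructed, take the frame $U=\Phi_z(\Phi_z^*\Phi_z)^{-1/2}$, so that $\|U-\iota\|_{H^2}\lesssim h$. For $\xi\in\RR^3$ and any $w$, as $n\to\infty$,
\begin{align}
2U^*(\xi\cdot\Pi)U&=h^{-1}(\xi\cdot e)I+2\diag\big(\xi\cdot(\kappa_0+\gamma_j)\big)+o(1)|\xi|,\label{eq:vel}\\
U^*H'[q_w]U&=w+o(1)|w|,\qquad U^*W_wU=w+o(1)|w|.\label{eq:pot}
\end{align}
So $M^\circ$ is a local diffeomorphism in the eight parameters $(\kappa,w)$. Let $u=(1,1,1)^\top$. There are thus parameters arbitrarily nearby at which $M^\circ$ is a small positive multiple of $(uu^*)^\circ$. There the operator has a twofold degeneracy with eigenspace $U(u^\perp)$. By continuity we may assume that \eqref{eq:vel} and \eqref{eq:pot} still hold. Let $M_2$ be the $2\times2$ effective Hamiltonian of this degeneracy. Its derivatives are the compressions of these matrices to $u^\perp$.

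{\it (a) The degeneracy is $\cX$-transversal, and $\rho_C\not\equiv0$ for every marking.} Indeed, a Hermitian matrix which annihilates $u$ and is orthogonal to every $w$ is diagonal, hence zero. So the compressions of the matrices $w$ fill all Hermitian operators on $u^\perp$. Now use \eqref{eq:pot}.

{\it (b) The map $\xi\mapsto\pd_kM_2[\xi]$ is injective.} Testing on differences of standard basis vectors shows that a diagonal matrix has scalar compression to $u^\perp$ only if it is scalar. Suppose $\pd_kM_2[\xi]=0$ with $|\xi|=1$, and let $\xi_\perp$ be the component of $\xi$ in $e^\perp$. The traceless part of the compression of \eqref{eq:vel} gives $n|\xi_\perp|=o(1)$. Its trace then gives $h^{-1}\xi\cdot e=o(1)$. This contradicts $|\xi|=1$.

Properties (a) and (b) persist at nearby degeneracies. If there were no Weyl points nearby, Lemma \ref{lem:curve} would give a curve of pairwise $\cX$-tangent degeneracies with $\dot k\ne0$. By (a) and Lemma \ref{lem:energy}, $\mu(t)$ would be constant. But $\dot\mu I=\pd_kM_2[\dot k]\ne0$ by (b). So Weyl points occur arbitrarily nearby, and Proposition \ref{prop:high} is proved.\qed

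\subsection{Proofs of Theorems \ref{thm:1} and \ref{thm:3}}
Theorem \ref{thm:3} is the first assertion of Proposition \ref{prop:high}. By the second assertion, the potentials with a Weyl point of energy greater than $N$ are dense in $p_*+\cX$. They form an open set by Lemma \ref{lem:M}. Intersecting with the open dense sets of Propositions \ref{prop:GN} and \ref{prop:distinct} proves the last statement of Theorem \ref{thm:1}.

By Baire's theorem, the intersection over all $N$ is a dense $G_\delta$. On it, (2) and (3) hold and the energies of the Weyl points are unbounded. Each band contains only finitely many Weyl points, so these energies tend to $+\infty$.\qed

\appendix
\section{Jets of Solutions and Quadratic Maps}

We first count the jets of solutions of a system in Cauchy--Kovalevskaya form,
\begin{equation}\label{eq:CK}
\pd_3^{m_i}f_i=F_i\big(x,\mu,(\pd^\beta f_j)_{|\beta|\le m_j,\ \beta_3<m_j}\big),\qquad i=1,\dots,r .
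\end{equation}
Here $x\in\RR^3$, $\mu\in\RR$, and the $F_i$ are smooth on an open set of arguments.

\begin{lemma}\label{lem:jets}
Fix $x_0$. Let $g$ be a fixed real expression depending smoothly, on this open set, on $x$, $\mu$ and finitely many derivatives of the $f_j$. For $N$ large, the $N$-jets of $g$ at $x_0$, over all $\mu$ and all smooth local solutions of \eqref{eq:CK}, form a meager subset of the space of $N$-jets of real functions.
\end{lemma}

\begin{proof}
Differentiate \eqref{eq:CK} and use induction on $\beta_3-m_i$. This expresses each $\pd^\beta f_i(x_0)$ with $|\beta|\le m_i+l$ as a smooth function of $\mu$ and of the numbers $\pd^{\beta'}f_j(x_0)$ with $\beta'_3<m_j$ and $|\beta'|\le m_j+l$. So the $N$-jets of $g$ lie in the image of a smooth map defined on an open set of dimension $\cO(N^2)$. The space of $N$-jets has dimension $\binom{N+3}{3}$. For large $N$, the image is a countable union of compact sets of measure zero.
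\end{proof}

The next lemma is an infinite-index variant of the regular zero criterion in \cite[Chapter 20]{AS}. We include a proof.

\begin{lemma}\label{lem:quad}
Let $Q$ be a quadratic map from a real vector space to $\RR^m$. Suppose that for each $\lambda\ne0$, the form $\lambda\cdot Q$ takes a positive value on every subspace of finite codimension. Then $Q$ maps every such subspace onto $\RR^m$, and $Q$ has a zero at which its differential is onto.
\end{lemma}

\begin{proof}
Call two vectors orthogonal if the bilinear map associated with $Q$ vanishes on them. Then $Q$ is additive on orthogonal vectors, and orthogonality to finitely many vectors is a condition of finite codimension. So the set $\mathcal K$ of values attained on every subspace of finite codimension is a convex cone. We prove $\mathcal K=\RR^m$ by induction on $m$, the case $m=0$ being trivial.

Fix $z\ne0$ and a subspace $Y$ of finite codimension. We claim that $Q(Y)$ contains a nonzero multiple of $z$. By induction, there are mutually orthogonal $q_i^\pm\in Y$ with $Q(q_i^\pm)=\pm e_i$ modulo $z$, where the $e_i$ form a basis of $\RR^m/\RR z$. If $Q(q_i^++q_i^-)\ne0$ for some $i$, the claim holds. Otherwise $Q$ maps the span of the $q_i^\pm$ onto a hyperplane not containing $z$. By hypothesis, some $q\in Y$ orthogonal to this span has $Q(q)$ outside the hyperplane. Adding a suitable vector of the span proves the claim.

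Since the intersection of two subspaces of finite codimension is again one, $z$ or $-z$ belongs to $\mathcal K$. Suppose $\mathcal K\ne\RR^m$. Then $\mathcal K$ lies in a half-space $\{\lambda\cdot z\ge0\}$, and hence contains $\{\lambda\cdot z>0\}$. Given any $z$ and $Y$, choose $q\in Y$ with $\lambda\cdot Q(q)<\lambda\cdot z$. Then $z-Q(q)\in\mathcal K$ is attained by a vector of $Y$ orthogonal to $q$, so $z\in Q(Y)$. Thus $\mathcal K=\RR^m$ after all.

Finally, choose $2m$ mutually orthogonal vectors whose values are the standard basis vectors and their negatives. Their sum is a zero of $Q$ at which the differential is onto.
\end{proof}

\end{document}
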